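\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sing}{\mathbf{Sing}}
\newcommand{\Reg}{\mathbf{Reg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}
\title[An explicit formula for closed geodesics]{An explicit formula for closed geodesics on rank one manifolds}
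\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zeta function of the closed geodesics on a compact rank one manifold of nonpositive curvature is meromorphic to the right of the entropy of the singular set. Its zeros and poles give an expansion of the smoothed counting function, with an error governed by that entropy. On surfaces the error is subexponential. This carries the continuation theorem of Giulietti, Liverani and Pollicott over to nonuniformly hyperbolic geodesic flows.

We also continue the Poincar\'e series, and we find the asymptotic number of closed geodesics in each homology class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Manifolds of rank one}
Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $d+1\ge2$ and of nonpositive sectional curvature, and $g^t$ is the geodesic flow on its unit tangent bundle $SM$. A vector is \textbf{singular} if its geodesic carries a nonzero perpendicular parallel Jacobi field, and \textbf{regular} otherwise. We assume that $M$ has \textbf{rank one}, which means that regular vectors exist.

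The singular vectors form a compact invariant set $\Sing$, on which hyperbolicity fails. Two entropies govern what follows:
\[
h=h_{\rm top}(g),\qquad h_0=h_{\rm top}(g|_{\Sing}),
\]
with $h_0=-\infty$ if $\Sing$ is empty, that is, if the flow is Anosov. Knieper proved that $h_0<h$ (\cite{Kni}; see also \cite{BCFT}). On a surface the Lyapunov exponents vanish on $\Sing$, so that $h_0\le0$. Gromov's graph manifolds have $0<h_0<h$.

\subsection{Reasons to study the zeta function}
Each nontrivial free homotopy class $c$ of oriented loops contains closed geodesics, all of the same length $\ell(c)$. The number $P_t$ of classes with $\ell(c)\le t$ satisfies
\begin{equation}\label{pgt}
P_t\sim \frac{e^{ht}}{ht}.
\end{equation}
This is the main statement of Gunesch's preprint \cite{Gun}. A published proof, which builds on that preprint, is due to Ricks \cite{Ric}.

Gunesch observes that one cannot expect a formula for $P_t$ itself. The same is true for prime numbers, and there Riemann's explicit formula takes its place: the fluctuations around the main term are described by the zeros of a zeta function. For closed geodesics the corresponding function is
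\[
\zeta(s)=\prod_{c\in\cP}\bigl(1-e^{-s\ell(c)}\bigr)^{-1},\qquad \re s>h,
\]
where $\cP$ is the set of primitive classes, those which are not proper powers. Formula \eqref{pgt} reflects its behavior on the line $\re s=h$. An explicit formula requires continuing it far beyond that line.

\subsection{Statement of the results}
We will show (Theorem \ref{thm:cont}):
\begin{center}
\emph{$\zeta$ extends meromorphically to the half-plane $\re s>h_0$.}
\end{center}
Call its zeros and poles there \textbf{resonances}, and let $m(\rho)$ be the order of the pole at $\rho$, counted negatively at a zero. For $\varphi\in C_c^\infty(\R)$ put $\hat\varphi(s)=\int\varphi(u)e^{su}du$. Our main result (Theorem \ref{thm:main}) is that for every $\sigma>h_0$
\begin{equation}\label{explicit}
\sum_{c\in\cP}\sum_{k\ge1}\ell(c)\,\varphi(k\ell(c)-t)
=\sum_{\re\rho>\sigma}m(\rho)\,\hat\varphi(\rho)\,e^{\rho t}+O(e^{\sigma t})
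\end{equation}
as $t\to\infty$. The term $\rho=h$ corresponds to \eqref{pgt}. On any nonpositively curved surface of genus at least two, the error is $O(e^{\epsilon t})$ for every $\epsilon>0$.

The method gives two further theorems. The Poincar\'e series of $M$, and the Laplace transform of the volume of spheres in the universal cover, are meromorphic in the same half-plane (Theorem \ref{thm:arcs}). Moreover, the number of classes of length at most $t$ in a given homology class $\alpha\in H_1(M,\Z)$ satisfies (Theorem \ref{thm:hom})
\[
P_t(\alpha)\sim C\,\frac{e^{ht}}{t^{1+b_1/2}},\qquad b_1=\dim H_1(M,\R).
\]

We do not estimate how closely resonances approach the line $\re s=h$, so no error term for the unsmoothed function $P_t$ is claimed. Remark \ref{rem:sharp} explains in what sense the bound $h_0$ is optimal.

\section{History}

\subsection{Negative curvature}
In constant curvature the continuation of $\zeta$ follows from Selberg's trace formula. In variable negative curvature Margulis proved \eqref{pgt} \cite{Mar}, and Smale asked whether $\zeta$ is meromorphic on $\C$ \cite{Sma}. Symbolic dynamics gives a continuation to a slightly larger half-plane \cite{PaPo}. Analytic flows were treated by Ruelle, Rugh and Fried \cite{Rue,Rug1,Fri}. For $C^\infty$ Anosov flows, Smale's question was answered by Giulietti, Liverani and Pollicott \cite{GLP}, and again by Dyatlov and Zworski \cite{DyZw}.

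For Anosov flows a formula of the type \eqref{explicit} is due to Jin and Zworski \cite{JiZw}. Dang and Rivi\`ere continued the Poincar\'e series in negative curvature \cite{DaRi}. Closed orbits in a homology class were counted by Phillips and Sarnak, Katsuda and Sunada, Lalley, and Pollicott \cite{PhSa,KaSu,Lal,Pol}. All of these works rely on uniform hyperbolicity.

\subsection{Beyond negative curvature}
Knieper proved the uniqueness of the measure of maximal entropy in rank one and used it to bound $P_t$ \cite{Kni}. After \cite{Gun,Ric}, formula \eqref{pgt} was extended to rank one manifolds without focal points by Wu \cite{Wu}, and to surfaces without conjugate points by Climenhaga, Knieper and War \cite{CKW}. These proofs use mixing and yield the leading term.

In discrete time, inducing has been used to continue the zeta functions of interval maps with a neutral fixed point (see \cite{Rug2}). Liao and Tong recently continued the zeta functions of hyperbolic orbits of smooth surface diffeomorphisms beyond their discs of convergence \cite{LiTo}. We have not found in the literature a continuation of $\zeta$ for a rank one manifold with $\Sing\ne\emptyset$.

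\subsection{The method and its sources}
We cut closed geodesics at random crossings of a section in the regular set. Long uncut pieces stay near $\Sing$, so their number grows at a rate close to $h_0$. Each piece is described by one point before its beginning and one point after its end. In these coordinates convexity makes it a contraction, with a factor that does not depend on its length. Its higher derivatives grow only polynomially with the length. Hence all smooth norms are summable in the same half-plane, and this is what allows us to reach $h_0$.

Such mixed coordinates go back to Rugh \cite{Rug1}. Monotone quadratic forms on Jacobi fields are a classical tool; see \cite{Kat}. Section \ref{sec:det} adapts the determinant method of Kitaev \cite{Kit} and Baladi and Tsujii \cite{BaTs} to countably many branches, and uses Ruelle's device of exterior powers \cite{Rue}. We prove everything that we need from it.

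\section{Geometry of orbit segments in nonpositive curvature}\label{sec:geom}

Let $\tilde M$ be the universal cover and $\Gamma$ the deck group. Fix $o\in\tilde M$ and put $|\gamma|=\dist(o,\gamma o)$. We write $c_v$ for the geodesic with initial vector $v$, and $B(r)$ for the open $r$-ball about $0$ in $\R^{2d}$. We use the following standard facts \cite{Bal}. The distance between two geodesics of $\tilde M$ is a convex function of time. A regular closed geodesic is the only closed geodesic in its homotopy class. A Jacobi field $J$ has convex norm, and
\begin{equation}\label{convex}
(|J|^2)''=2|J'|^2-2\ang{R(J,\dot c)\dot c,J}\ge 2|J'|^2 .
\end{equation}
Fix numbers $\sigma>\sigma_0>h_0$. All constants may depend on them.

\subsection{Orbits near the singular set}
\begin{lemma}\label{lem:count}
There is an open set $U\supset\Sing$, empty if $\Sing$ is empty, with the following property. For $R>0$ let $\Gamma_R$ be the set of $\gamma\in\Gamma$ such that some geodesic segment joins the $R$-balls about $o$ and $\gamma o$, and is tangent to the lift of $U$ except possibly within distance $R$ of its ends. Then $\sum_{\gamma\in\Gamma_R}e^{-\sigma_0|\gamma|}<\infty$.
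\end{lemma}
\begin{proof}
If $U$ is empty, then $\Gamma_R$ is finite. So let $\Sing\neq\emptyset$, choose $\sigma'\in(h_0,\sigma_0)$, and let $\epsilon$ be a quarter of the injectivity radius. By the definition of entropy there are $S>0$ and a set $\mathcal E$ of at most $e^{\sigma'S}$ vectors such that the open set
\[
U=\bigcup_{e\in\mathcal E}\{v:\dist(c_v(t),c_e(t))<\epsilon\text{ for }0\le t\le S\}
\]
contains $\Sing$.

Apart from finitely many $\gamma$, we can shorten a segment as in the statement by a bounded amount at both ends, so that it is tangent to $U$ and has length $kS$ with $k\ge 1$. Record a suitable element of $\mathcal E$ for each of its $k$ parts of length $S$. Record also an $\epsilon$-ball containing its initial point, taken from a fixed finite family. Two segments with the same record stay $2\epsilon$-close in $M$, hence in $\tilde M$. So a record determines $\gamma$ up to boundedly many choices. Since $|\gamma|=kS+O(1)$, the sum is at most $C\sum_ke^{(\sigma'-\sigma_0)kS}$.
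\end{proof}

\subsection{A section in the regular set}
Let $\Reg_T$ be the set of $v$ such that no nonzero perpendicular Jacobi field along $c_v$ is parallel on $[-T,T]$. These sets are open, increase with $T$, and exhaust the regular set. Fix $T\ge1$ such that $\Reg_T$ contains the compact set $SM\setminus U$. The next lemma is a standard construction, as in \cite{BoWa}.

\begin{lemma}\label{lem:section}
There are a finite disjoint union $\Sigma\subset\Reg_T$ of closed smooth $2d$-discs transverse to the flow, and a smooth function $\beta:\Sigma\to[0,1]$ vanishing near $\partial\Sigma$, such that every $v\notin U$ satisfies $g^tv\in\{\beta=1\}$ for some $|t|<1$.
\end{lemma}
\begin{proof}
Cover $SM\setminus U$ by the interiors of finitely many short flow boxes in $\Reg_T$, and treat their central discs $D$ in turn. The discs already chosen meet each short orbit segment in a finite set. So every point of $D$ has a disc neighborhood $D'$ such that $g^tD'$ misses them for an open set of small times $t$. Cover $D$ by the interiors of finitely many such $D'$, and move these by distinct such times. In the end every $v\notin U$ meets the interior of $\Sigma$ at a time $|t|<1$. By compactness a compact part of the interior suffices, and we take $\beta=1$ there.
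\end{proof}

Put $p=\beta^2$. Let $\tau_0\in(0,1]$ be a lower bound for the time between two crossings of $\Sigma$.

\subsection{Coordinates}
Let $v\in\supp\beta$, and lift a neighborhood of $v$ in $\Sigma$ to $S\tilde M$. Let $H_v^\pm$ be the image under $\exp$ of the orthogonal complement of $g^{\pm T}v$, identified with $\R^d$ by normal coordinates. For $u\in\Sigma$ near $v$, the geodesic $c_u$ crosses $H_v^-$ at a point $x$ and $H_v^+$ at a point $y$, at times near $-T$ and $T$.

Tangent vectors of $\Sigma$ at $u$ correspond to perpendicular Jacobi fields along $c_u$. At $u=v$ the differential of $u\mapsto(x,y)$ is the isomorphism $J\mapsto(J(-T),J(T))$. By compactness there is $\delta_0\in(0,1)$ such that, for every $v$, this map is a chart from an open set $O_v(\delta_0)$ in the interior of $\Sigma$ onto $B(\delta_0)$, with uniformly bounded derivatives. For $\delta\le\delta_0$ let $O_v(\delta)$ be the preimage of $B(\delta)$. We take $\delta_0$ so small that the charts have diameter less than $\tau_0$. A geodesic of $\tilde M$ then meets a lifted chart at most once.

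\begin{lemma}[Contraction]\label{lem:contr}
If $\delta_0$ is small enough, there is $\theta\in(0,1)$ with the following properties. Let $u\in O_v(\delta_0)$, and let $J$ be a perpendicular Jacobi field along $c_u$, with coordinates $(\dot x,\dot y)$ at $u$.
\begin{enumerate}
\item If $g^\tau u\in O_{v'}(\delta_0)$ with $\tau>0$, and $J$ has coordinates $(\dot x',\dot y')$ there, then
\[
|\dot x'|^2+|\dot y|^2\le\theta^2\bigl(|\dot x|^2+|\dot y'|^2\bigr).
\]
\item If $J$ vanishes at a time $t\le-T-1$, then $|\dot x|\le\theta|\dot y|$. If it vanishes at a time $t\ge T+1$, then $|\dot y|\le\theta|\dot x|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $F(t)=|J(t+T)|^2-|J(t-T)|^2$. By \eqref{convex},
\[
F'(t)\ge2\int_{t-T}^{t+T}|J'|^2\ge0,
\]
and $F'(0)>0$ if $J\neq0$, since $u\in\Reg_T$. So $F(\tau_0/2)-F(0)$ and $F(0)-F(-\tau_0/2)$ are positive definite quadratic forms in $J$, uniformly on the compact set $\Sigma$. As $\delta_0\to0$, the form $F(0)$ approaches $|\dot y|^2-|\dot x|^2$ uniformly. Hence there is $\kappa\in(0,1)$ such that for small $\delta_0$
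\begin{align*}
F(\tau_0/2)&\ge(1+\kappa)|\dot y|^2-(1-\kappa)|\dot x|^2,\\
F(-\tau_0/2)&\le(1-\kappa)|\dot y|^2-(1+\kappa)|\dot x|^2 .
\end{align*}
Put $\theta^2=(1-\kappa)/(1+\kappa)$. In case (1) we have $\tau\ge\tau_0$, so $F(\tau_0/2)\le F(\tau-\tau_0/2)$. Apply the first inequality at $u$ and the second at $g^\tau u$. In the first case of (2), $|J|$ is nondecreasing from time $-T-1$ on, so $F(-\tau_0/2)\ge0$. The other case is symmetric.
\end{proof}

\subsection{Blocks}
Let $\delta>0$ be small compared with $\delta_0$ and $\tau_0$. Choose points $v_i$, indexed by a finite set $I$, such that the sets $O_i=O_{v_i}(\delta)$ cover $\supp\beta$. Choose nonnegative $\beta_i\in C_c^\infty(O_i)$ with $\sum\beta_i^2=p$. We keep the same names for the chosen lifts, and write $H_i^\pm=H_{v_i}^\pm$.

\begin{defn}
A \textbf{block} is a triple $a=(i,j,\gamma)\in I\times I\times\Gamma$ such that some geodesic passes through $O_i$ at time $0$, passes through $\gamma O_j$ at a time $\tau>0$, and does not meet the lift of $\{p=1\}$ in between.
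\end{defn}

Such a geodesic is tangent to $U$ for $1\le t\le\tau-1$, by Lemma \ref{lem:section}. So $\gamma\in\Gamma_R$ for a fixed $R$, and
\begin{equation}\label{blocksum}
\sum_{a=(i,j,\gamma)}e^{-\sigma_0|\gamma|}<\infty .
\end{equation}

Fix a block $a$. For $z=(x,y')\in B(4\delta)$ let $c_z$ be the geodesic from $x\in H_i^-$ to $y'\in\gamma H_j^+$. Its endpoints are $O(\delta)$-close to the points at times $-T$ and $\tau+T$ on the geodesic in the definition. By convexity the two geodesics are $O(\delta)$-close all along, as are their tangent vectors, with constants independent of $a$. Since $\delta$ is small, $c_z$ passes through $O_{v_i}(\delta_0)$ at a vector $u$, and through $\gamma O_{v_j}(\delta_0)$ at a vector $u'$, a time $\tau_a(z)$ later. This time is $\tau+O(\delta)$, hence positive, and so
\[
\tau_a(z)\ge\tau_0,\qquad \tau_a(z)=|\gamma|+O(1).
\]
Write the coordinates of $u$ as $(x,Y_a(z))$ and those of $u'$ as $(X_a(z),y')$. By Lemma \ref{lem:contr}, the map $\Phi_a=(X_a,Y_a)$ satisfies $\|D\Phi_a\|\le\theta$. Define
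\[
f_a(z)=\beta_i(u)\,\beta_j(u')\prod_{0<t<\tau_a(z),\ g^tu\in\Sigma}\bigl(1-p(g^tu)\bigr).
\]
This function is supported in $B(2\delta)$. It is smooth, because $p$ vanishes near $\partial\Sigma$ and no crossing in the product is closer than $\tau_0$ to an end.

\begin{lemma}[Polynomial bounds]\label{lem:poly}
For every $N$, the $C^N$ norms of $\Phi_a$, $\tau_a$ and $f_a$ on $B(4\delta)$ are at most $C_N(1+|\gamma|)^{C_N}$.
\end{lemma}
\begin{proof}
Fix $z_0$, let $l\ge 1$ be the length of $c_{z_0}$, and parametrize all $c_z$ affinely on $[0,l]$. Let $W$ be an iterated covariant derivative of $c_z(t)$ with respect to $z$, taken at $z_0$. Differentiating the geodesic equation and commuting derivatives gives
\[
W''+R(W,\dot c)\dot c=G .
\]
Here $G$ is a universal polynomial in $\dot c$, in covariant derivatives of the curvature, and in the fields $W_1,W_1'$ of lower order. For first derivatives, $G=0$. Nonpositive curvature gives $|W|''\ge-|G|$ wherever $W\ne0$. Therefore
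\[
\max|W|\le|W(0)|+|W(l)|+l^2\max|G| .
\]
The boundary values are bounded independently of $a$. The equation, used on intervals of length one, also gives $\max|W'|\le C(\max|W|+\max|G|)$. By induction all $z$-derivatives of $\dot c_z(t)$ are bounded by polynomials in $l$, uniformly in $t$.

The crossings of $\Sigma$ and of the hypersurfaces $H^\pm$ that we use are uniformly transverse. By the implicit function theorem their times and positions obey polynomial bounds too. This settles $\Phi_a$ and $\tau_a$. Finally, $f_a$ is locally a product of $O(l)$ factors with values in $[0,1]$ and polynomially bounded derivatives. A derivative of order $N$ of the product has $O(l^N)$ terms, and at most $N$ factors are differentiated in each term.
\end{proof}

We now compose each $\Phi_a$ with one fixed smooth radial $1$-Lipschitz map $\R^{2d}\to B(4\delta)$ which is the identity on $B(2\delta)$ and has bounded derivatives. Then $\Phi_a$ is defined on all of $\R^{2d}$, takes values in $B(1)$, and satisfies the same estimates.

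\section{The dynamical determinant}\label{sec:det}

This section is independent of the geometry. Write $\ang s=1+|s|$.

\subsection{Families of contractions}
Let $\mathcal A$ be a countable set and $V$ a finite-dimensional Hermitian space. For $a\in\mathcal A$ let $\Phi_a=(X_a,Y_a):\R^{2d}\to B(1)$ be smooth, with $\|D\Phi_a\|\le\theta<1$. Let $w_a\in C_c^\infty(B(1),\operatorname{End}V)$ depend holomorphically on $s$ for $\re s>\sigma$. Assume that for some $\tau_0>0$ and all $N,N'\ge0$
\begin{equation}\label{hyp}
\sum_a\|w_a\|_{C^N}\bigl(1+\|\Phi_a\|_{C^{N'}}\bigr)^{N'}\le C_{N,N'}\ang s^Ne^{-\tau_0\re s}.
\end{equation}
The $w_a$ may also depend holomorphically on further parameters, provided that \eqref{hyp} is uniform in them. The functions constructed below are then jointly holomorphic. Our bounds depend only on $d,\theta,\sigma,\tau_0,\dim V$ and the constants in \eqref{hyp}.

For a word $\ba=(a_1,\dots,a_n)$ we use variables $z_k=(x_k,y_{k+1})\in\R^{2d}$, with indices modulo $n$, and put
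\[
\inn_k=(x_k,Y_{a_k}(z_k)),\qquad \out_k=(X_{a_k}(z_k),y_{k+1}).
\]
Let $\Phi_\ba$ be the self-map of $\R^{2dn}$ whose $x_k$-component is $X_{a_{k-1}}(z_{k-1})$ and whose $y_k$-component is $Y_{a_k}(z_k)$. It is a $\theta$-contraction. Up to the order and the signs of the coordinates, the map $\bz\mapsto(\inn_k-\out_{k-1})_k$ equals $\mathrm{id}-\Phi_\ba$. So it is a diffeomorphism of $\R^{2dn}$, whose Jacobian has absolute value
\begin{equation}\label{jac}
\Delta_\ba=\det(1-D\Phi_\ba)\ge(1-\theta)^{2dn}.
\end{equation}
In particular, the equations $\inn_k=\out_{k-1}$ have exactly one solution. Evaluating at that solution, put
\[
N_n(s)=\sum_{\ba\in\mathcal A^n}\tr\bigl(w_{a_n}(z_n)\cdots w_{a_1}(z_1)\bigr),
\]
and let $N_n^\flat(s)$ be the same sum with each term divided by $\Delta_\ba$. Both are $O((Ce^{-\tau_0\re s})^n)$.

Call a function $D$ \textbf{tame} if it is holomorphic for $\re s>\sigma$, satisfies $|D(s)|\le\exp(C\ang s^{8d})$ there, and tends to $1$ uniformly as $\re s\to\infty$. Products of tame functions are tame.

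\subsection{Continuation of the determinant}
\begin{prop}\label{prop:flat}
The function $D(s)=\exp(-\sum_nN_n^\flat(s)/n)$, defined for large $\re s$, extends to a tame function.
\end{prop}
\begin{proof}
\emph{Step 1. Approximation by Fredholm determinants.}
For frequencies $\omega=(\xi,\eta)$ and $\omega'=(\xi',\eta')$ in $\R^{2d}$ define the smooth bounded kernel
\[
L(\omega',\omega)=(2\pi)^{-2d}\sum_a\int w_a(z)\,e^{i\phi_a(z)}dz,
\]
where $z=(x,y')$ and
\[
\phi_a=\xi\cdot x+\eta\cdot Y_a(z)-\xi'\cdot X_a(z)-\eta'\cdot y' .
\]
For any ball $\mathcal B$ it defines a trace class operator on $L^2(\mathcal B,V)$, holomorphic in $s$. We always take $\mathcal B$ to contain the supports of the cutoffs in use.

Let $\psi_1,\dots,\psi_n\in C_c^\infty(\R^{2d})$ have inverse Fourier transforms $\check\psi_k$. Integrating out the frequencies gives
\begin{multline}\label{trace}
\tr(L\psi_n\cdots L\psi_1)\\
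=\sum_\ba\int\tr\bigl(w_{a_n}(z_n)\cdots w_{a_1}(z_1)\bigr)\prod_{k=1}^n\check\psi_k(\inn_k-\out_{k-1})\,d\bz .
\end{multline}
Take the differences $\inn_k-\out_{k-1}$ as new variables. By \eqref{jac}, the expression \eqref{trace} is at most $\dim V\,(Ce^{-\tau_0\re s})^n\prod_k\|\check\psi_k\|_{L^1}$ in absolute value.

The kernel of $L\psi_n\cdots L\psi_2L$ is given by the same integral without the trace, with $\check\psi_1$ replaced by a factor of constant modulus. On the support of the integrand $|\inn_1-\out_n|<4$, so we may insert the indicator function of $B(4)$ in place of $\check\psi_1$. Hence, for all $\omega,\omega'$,
\begin{equation}\label{chain}
\|(L\psi_n\cdots L\psi_2L)(\omega',\omega)\|\le C^n\prod_{k=2}^n\|\check\psi_k\|_{L^1}.
\end{equation}

Fix a smooth $\psi:\R^{2d}\to[0,1]$ which equals $1$ on $B(1)$ and is supported in $B(2)$. For $\Lambda'$ a power of $2$, put $\Psi_{\Lambda'}(\omega)=\psi(\omega/\Lambda')$ and $D_{\Lambda'}(s)=\det(1-L\Psi_{\Lambda'})$. The functions $\check\Psi_{\Lambda'}$ form an approximate identity with constant $L^1$ norm. So \eqref{trace} and dominated convergence show that $\tr(L\Psi_{\Lambda'})^n\to N_n^\flat$ as $\Lambda'\to\infty$, and that $D_{\Lambda'}(s)\to D(s)$ for large $\re s$. By Vitali's theorem it suffices to prove
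\begin{equation}\label{goal}
|D_{\Lambda'}(s)|\le\exp(C\ang s^{8d})\qquad(\re s>\sigma),
\end{equation}
uniformly in $\Lambda'$.

\emph{Step 2. Cells.}
Put $Q(\omega)=|\xi|^2-|\eta|^2$, and fix $\varepsilon>0$ with $\theta^2(1+2\varepsilon)<1-2\varepsilon$. Write $\psi(\omega/2)-\psi(\omega)$ as a finite sum of smooth functions $\psi^\nu$ whose supports lie in $\{1\le|\omega|\le4\}$ and have diameter very small compared with $\varepsilon$.

Let $\Lambda$ be a power of $2$, to be chosen in Step 4. A \textbf{cell} of level $j\ge0$ is the support of one of the functions $\psi^\nu(\omega/2^j\Lambda)$. The inverse Fourier transforms of these functions have uniformly bounded $L^1$ norms. We also regard each single point of $B(2\Lambda)$ as a \textbf{degenerate cell} of level $0$. In a pair of cells $(A,A')$, at least one will always be nondegenerate. We denote their levels by $j,j'$, and put $j^*=\max(j,j')$.

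Call $(A,A')$ \textbf{admissible} if
\[
Q(\omega')-Q(\omega)\ge2\varepsilon(|\omega|^2+|\omega'|^2)
\]
for some $\omega\in A$ and $\omega'\in A'$. Since cells are small, the same inequality with $\varepsilon$ in place of $2\varepsilon$ then holds on all of $A\times A'$.

If the pair is not admissible, then on $A\times A'$ we have
\[
(1-2\varepsilon)|(\xi',\eta)|^2\le(1+2\varepsilon)|(\xi,\eta')|^2 .
\]
Since $\nabla\phi_a=(\xi,-\eta')-D\Phi_a^{\mathsf T}(\xi',-\eta)$, the choice of $\varepsilon$ gives
\[
|\nabla\phi_a|\ge C^{-1}(|\omega|+|\omega'|)\ge C^{-1}2^{j^*}\Lambda .
\]
Integrating by parts $N$ times and using \eqref{hyp}, we get
\begin{equation}\label{nonstat}
\|L(\omega',\omega)\|\le C_N\ang s^N(2^{j^*}\Lambda)^{-N}\qquad(\omega\in A,\ \omega'\in A').
\end{equation}

\emph{Step 3. An escape function.}
Choose a point $\omega_A$ in each cell and put
\[
E(A)=\int_0^{Q(\omega_A)/\Lambda^2}\frac{dt}{1+|t|}.
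\]
Then $|E(A)|\le C(1+j)$. We claim that for some $\varepsilon_1>0$ all admissible pairs satisfy
\begin{equation}\label{escape}
E(A')-E(A)\ge\varepsilon_1(1+|j-j'|).
\end{equation}
Let $r$ be the larger of the numbers $|\omega_A|/\Lambda$ and $|\omega_{A'}|/\Lambda$. Let $r_0$ be the maximum of $1$ and the smaller one. The difference in \eqref{escape} is the integral of $(1+|t|)^{-1}$ over an interval of length at least $\varepsilon r^2$, which has an endpoint of modulus at most $r_0^2$. So it is at least $\log(1+\varepsilon r^2/2r_0^2)$. Since $r/r_0\ge\max(1,2^{|j-j'|-2})$, the claim follows.

\emph{Step 4. High frequencies.}
Let $\Lambda'>\Lambda$, and put $\Xi=\Psi_{\Lambda'}-\Psi_\Lambda$. This is a finite sum of the cutoffs of nondegenerate cells. We expand $\tr(L\Xi)^n$ as a sum over cyclic sequences of such cells. Likewise, for $n\ge1$ we expand the kernel of $(L\Xi)^nL$ at $(\omega',\omega)\in B(2\Lambda)^2$ as a sum over sequences which begin with the degenerate cell $\{\omega\}$ and end with $\{\omega'\}$. By \eqref{escape}, every cyclic sequence contains a non-admissible pair.

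Consider one term. For each non-admissible consecutive pair, estimate the corresponding factor $L$ by \eqref{nonstat}, and integrate its frequency variables trivially. The volumes of the two cells cost at most $C(2^{j^*}\Lambda)^{4d}$. The remaining factors form strings to which \eqref{chain} applies. So the term is bounded by a constant times the product, over all consecutive pairs, of
\[
K(A,A')=\begin{cases}C_0&\text{if $(A,A')$ is admissible,}\\ C_N\ang s^N(2^{j^*}\Lambda)^{4d-N}&\text{otherwise.}\end{cases}
\]
Here $C_0$ is independent of $N$, $\Lambda$ and $s$.

Put $\tilde K(A,A')=K(A,A')e^{-\mu(E(A')-E(A))}$. Replacing $K$ by $\tilde K$ does not change a cyclic product, and changes a product between degenerate cells by a factor at most $e^{C\mu}$. We make three choices, in order.

First, there are boundedly many nondegenerate cells of each level. So by \eqref{escape} we can choose $\mu$ such that, for every $A$, the sum of $\tilde K(A,A')$ over the nondegenerate $A'$ with $(A,A')$ admissible is at most $1/4$.

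Second, for non-admissible pairs
\[
\tilde K(A,A')\le C_Ne^{C\mu}\ang s^N\Lambda^{4d-N}\bigl(2^{4d-N}e^{C\mu}\bigr)^{j^*}.
\]
Choose $N\ge8d$ so that the last bracket is at most $1/2$.

Third, choose $\Lambda$ between $C_1\ang s^2$ and $2C_1\ang s^2$, where $C_1$ is so large that this bound, summed over all pairs of nondegenerate cells, is at most $1/4$. The same is then true of its sum over the pairs containing one fixed degenerate cell.

Now $\tilde K$ is bounded, and its row sums over nondegenerate cells are at most $1/2$. In a cyclic sequence we single out one non-admissible pair, for which there are $n$ possible positions. It follows that
\[
|\tr(L\Xi)^n|\le Cn2^{-n},\qquad \|((L\Xi)^nL)(\omega',\omega)\|\le C2^{-n}\ \text{ on }B(2\Lambda)^2 .
\]

\emph{Step 5. Conclusion.}
The first estimate shows that $\lambda\mapsto\det(1-\lambda L\Xi)$ has no zeros for $|\lambda|<2$, and that $|\det(1-L\Xi)|\le C$. So $L\Xi$ has spectral radius at most $1/2$. With $G=\sum_{n\ge0}(L\Xi)^nL$ we obtain
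\[
D_{\Lambda'}=\det(1-L\Xi)\,\det(1-G\Psi_\Lambda).
\]
The last determinant may be computed on $L^2(B(2\Lambda),V)$, where the kernel of $G\Psi_\Lambda$ is continuous and, by the second estimate, bounded by a constant. A trace class operator $G_1$ satisfies
\[
|\det(1-G_1)|\le\exp\bigl(|\tr G_1|+\tfrac12\|G_1\|_{HS}^2\bigr)
\]
(see \cite[Chapter 9]{Sim}). Hence $|D_{\Lambda'}|\le\exp(C\Lambda^{4d})$, which is \eqref{goal}. If $\Lambda'\le\Lambda$, apply the last inequality directly to $L\Psi_{\Lambda'}$.
\end{proof}

\subsection{Removing the Jacobian}
\begin{thm}\label{thm:abstract}
There are tame functions $D_0,\dots,D_{2d}$ such that, for large $\re s$,
\[
\exp\sum_{n\ge1}\frac{N_n(s)}n=\prod_{k=0}^{2d}D_k(s)^{(-1)^{d+k+1}}.
\]
\end{thm}
\begin{proof}
For a matrix $P=\left(\begin{smallmatrix}X_x&X_y\\Y_x&Y_y\end{smallmatrix}\right)$ with $d\times d$ blocks, put
\[
S_1=\begin{pmatrix}1&-X_y\\0&-Y_y\end{pmatrix},\qquad S_0=\begin{pmatrix}X_x&0\\Y_x&-1\end{pmatrix}.
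\]
The equation $(x',y)=P(x,y')$ is equivalent to $S_1(x',y')=S_0(x,y)$. If $Y_y$ is invertible, put $F=S_1^{-1}S_0$ and $W_k(P)=\det Y_y\cdot\bigwedge^kF$. By Cramer's rule each entry of $W_k(P)$ is, up to sign, the determinant of a matrix obtained from $S_1$ by replacing $k$ columns with columns of $S_0$. So $W_k$ extends to a polynomial in $P$.

Put $P_l=D\Phi_{a_l}(z_l)$, and suppose first that all blocks $Y_{y,l}$ are invertible. A cyclic permutation of the $y$-rows, of sign $(-1)^{d(n-1)}$, turns $1-D\Phi_\ba$ into the block cyclic matrix with rows $S_{1,l}(x_{l+1},y_{l+1})-S_{0,l}(x_l,y_l)$. The determinant of that matrix is $\prod_l\det S_{1,l}\cdot\det(1-F_n\cdots F_1)$. Since $\det S_1=(-1)^d\det Y_y$, we get
\begin{equation}\label{ext}
\begin{split}
\Delta_\ba&=(-1)^d\prod_l\det Y_{y,l}\cdot\det(1-F_n\cdots F_1)\\
&=\sum_{k=0}^{2d}(-1)^{d+k}\tr\bigl(W_k(P_n)\cdots W_k(P_1)\bigr).
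\end{split}
\end{equation}
By continuity the outer terms agree for all matrices $P_l$. The weights $w_a\otimes W_k(D\Phi_a)$ again satisfy \eqref{hyp}. Let $D_k$ be the function which Proposition \ref{prop:flat} associates with them. The claim follows from \eqref{ext}.
\end{proof}

\section{Counting closed geodesics}

\subsection{Marked geodesics}
For a character $\chi:H_1(M,\Z)\to\C^*$ put
\[
\zeta(s,\chi)=\prod_{c\in\cP}\bigl(1-\chi(c)e^{-s\ell(c)}\bigr)^{-1}.
\]
We let $\chi$ range over a neighborhood $\Omega$ of the unitary characters on which $|\chi(\gamma)|\le Ce^{(\sigma-\sigma_0)|\gamma|/2}$.

We apply Section \ref{sec:det} with $\mathcal A$ the set of blocks and $V=\C^I$. Let $e_{ji}$ be the matrix unit which sends the $i$-th basis vector to the $j$-th. For $a=(i,j,\gamma)$ put
\[
w_a(z)=\chi(\gamma)\,f_a(z)\,e^{-s\tau_a(z)}\,e_{ji}.
\]
Condition \eqref{hyp} follows from \eqref{blocksum} and Lemma \ref{lem:poly}. Indeed, for $\re s>\sigma$ we have
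\[
|e^{-s\tau_a(z)}|\le Ce^{-\tau_0(\re s-\sigma)}e^{-\sigma|\gamma|},
\]
and the gap between $\sigma$ and $\sigma_0$ absorbs both $\chi$ and all polynomial factors.

\begin{prop}\label{prop:marks}
For large $\re s$,
\[
\log\zeta(s,\chi)=\sum_{n\ge1}\frac{N_n(s,\chi)}{n}+\mathcal R(s,\chi),
\]
where $\mathcal R$ is holomorphic and bounded for $\re s>\sigma$ and $\chi\in\Omega$, and tends to $0$ uniformly as $\re s\to\infty$.
\end{prop}
\begin{proof}
A word contributes to $N_n$ only if its indices match cyclically and all $z_k$ lie in $B(2\delta)$. The equations $\inn_k=\out_{k-1}$ then say that the final vector of each segment is, in $SM$, the initial vector of the next. So the segments form a closed geodesic, possibly traversed several times. On it $n$ crossings of $\Sigma$ are marked, each mark carries an index $i\in I$, and one mark is distinguished as the first.

Conversely, give such a marked geodesic the factor $\beta_i^2$ at each mark and $1-p$ at each other crossing. If the product is nonzero, the marks cut the geodesic into blocks. It therefore comes from exactly one word, and it is the unique solution of the equations for that word. Summing over the indices turns $\beta_i^2$ into $p$. Thus a set of marks is weighted by the probability of obtaining it when each crossing is marked independently with probability $p$.

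Choose a closed geodesic in every class $c\in\cP$, and let $\pi(c)$ be the product of $1-p$ over its crossings of $\Sigma$. A closed geodesic which meets $\Sigma$ is regular, hence alone in its homotopy class. It is therefore the $k$-th iterate of the chosen geodesic of a unique $c\in\cP$, for a unique $k$. Rotation by $\ell(c)$ generates a group of order $k$ which acts freely on the pairs (set of marks, first mark). The marked geodesics above are the orbits of this action. The factor $1/n$ cancels the choice of the first mark, and the nonempty sets of marks have total probability $1-\pi(c)^k$. Hence the formula holds with
\[
\mathcal R(s,\chi)=\sum_{c\in\cP}\sum_{k\ge1}\frac1k\,\pi(c)^k\chi(c)^ke^{-sk\ell(c)} .
\]

If $\pi(c)\ne0$, the geodesic of $c$ avoids $\{p=1\}$ and so lies in $U$. Then $U\ne\emptyset$, so $\sigma_0>0$, and $c$ is represented by some $\gamma\in\Gamma_R$ with $|\gamma|=\ell(c)+O(1)$, for a fixed $R$. Also $|\chi(c)|\le e^{(\sigma-\sigma_0)\ell(c)/2}$, as one sees by considering powers of $\gamma$. Lemma \ref{lem:count} now gives the assertions about $\mathcal R$.
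\end{proof}

\begin{thm}[Meromorphic continuation]\label{thm:cont}
Let $M$ be a closed $C^\infty$ rank one manifold of nonpositive curvature and of dimension $d+1$. Then $\zeta$ extends meromorphically to $\re s>h_0$. More precisely, for every $\sigma>h_0$ we have $\zeta=D_-/D_+$ on $\re s>\sigma$, where $D_\pm$ are holomorphic, tend to $1$ uniformly as $\re s\to\infty$, and satisfy
\[
|D_\pm(s)|\le\exp\bigl(C_\sigma(1+|s|)^{8d}\bigr).
\]
The same holds for $\zeta(s,\chi)$ when $\chi$ is unitary.
\end{thm}
\begin{proof}
By Proposition \ref{prop:marks} and Theorem \ref{thm:abstract},
\begin{equation}\label{factor}
\zeta(s,\chi)=e^{\mathcal R(s,\chi)}\prod_{k=0}^{2d}D_k(s,\chi)^{(-1)^{d+k+1}},
\end{equation}
and $e^{\mathcal R}$ and all $D_k$ are tame. The number $\sigma>h_0$ was arbitrary.
\end{proof}

If $\Sing$ is empty, this is the theorem of \cite{GLP} for geodesic flows of nonpositive curvature.

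\begin{remark}\label{rem:sharp}
By Lemma \ref{lem:count} the singular classes contribute a factor with neither zeros nor poles in $\re s>h_0$. So the product $\zeta_{\Reg}$ over the regular classes is meromorphic there too. For the pair $(\zeta,\zeta_{\Reg})$ the half-plane cannot be enlarged in general.

To see this, take Heintze's example. Cut off the cusps of a finite volume hyperbolic $3$-manifold and form the double. Give each neck a metric $dr^2+f(r)^2g_{T^2}$, where $f$ is even, $f''>0$, and $f$ is proportional to $e^{|r|}$ for large $|r|$. The only planes of zero curvature are tangent to the flat tori $r=0$. So $\Sing$ consists of the vectors tangent to these tori, and $h_0=0$. The primitive vectors in the lattice of one torus give $\log(\zeta/\zeta_{\Reg})(s)\ge C^{-1}s^{-2}$ as $s\downarrow0$. Hence $\zeta$ and $\zeta_{\Reg}$ are not both meromorphic at $0$. We do not decide whether $\zeta$ alone can be continued further in this example.
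\end{remark}

\subsection{Geodesic arcs and volume}
\begin{thm}\label{thm:arcs}
For all $q,q'\in\tilde M$ the functions
\[
\eta(s;q,q')=\sum_{\gamma\in\Gamma}e^{-s\dist(q,\gamma q')}\quad\text{and}\quad\int_{\tilde M}e^{-s\dist(q,y)}\,d\mathrm{vol}(y)
\]
extend meromorphically to $\re s>h_0$.
\end{thm}
\begin{proof}
We may keep $q,q'$ in a fixed compact set. Take a smooth function $r:\R\to[0,1]$ which is $0$ for $t\le T+2$ and $1$ for $t\ge T+3$. Consider the segment from $q$ to $\gamma q'$, of length $l$. Mark each crossing of $\Sigma$ with probability $p$. Independently, call the crossing at time $t$ \emph{initial} with probability $r(t)$, and \emph{final} with probability $r(l-t)$. Let $t_-$ be the first initial mark and $t_+$ the last final mark.

With probability one, $t_-$ and $t_+$ exist and $t_-\le t_+$, unless the segment is tangent to $U$ for $T+4\le t\le l-T-4$. By Lemma \ref{lem:count} we may therefore multiply each term of $\eta$ by the probability of this event. The series changes by a function which is holomorphic and bounded for $\re s>\sigma$.

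The marks from $t_-$ to $t_+$ cut the segment into a head, some blocks, and a tail. We describe heads in the same way as blocks. A head is a pair $(j,\gamma)$ such that some geodesic from $q$ reaches $\gamma O_j$ at a time $\tau\ge T+2$, and avoids $\{p=1\}$ at the times in $[T+3,\tau)$. For $|y'|<4\delta$, the geodesic from $q$ to $y'\in\gamma H_j^+$ meets the chart at a vector $u'$ with coordinates $(X(y'),y')$, at a time $\tau^h(y')\ge T+1$. By Lemma \ref{lem:contr}(2), $\|DX\|\le\theta$. Put
\[
f^h(y')=\beta_j(u')\,r(\tau^h)\prod(1-p\,r(t)),
\]
where the product runs over the crossings at times $0<t<\tau^h$. Reversing time, we obtain tails $(i,\gamma)$, which end at $\gamma q'$, together with functions $Y(x)$, $\tau^t(x)$ and $f^t(x)$. The proofs of \eqref{blocksum} and Lemma \ref{lem:poly} apply to heads and tails, uniformly in $q,q'$.

Enlarge $\mathcal A$ by one letter for each pair consisting of a tail and a head. Give it the map $\Phi(x,y')=(X(y'),Y(x))$, extended to $\R^{2d}$ as before, and the weight
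\[
\lambda\,f^t(x)f^h(y')\,e^{-s(\tau^t(x)+\tau^h(y'))}\,e_{ji},\qquad|\lambda|<1 .
\]
Take $\chi=1$. Then \eqref{hyp} still holds. The coefficient of $\lambda$ in $\sum N_n/n$ is a sum over the words which contain exactly one new letter. Rotating this letter to the first place cancels the factor $1/n$. As in Proposition \ref{prop:marks}, these words correspond to the marked segments, and their weights add up to the probabilities above. So this coefficient is the modified Poincar\'e series.

By Theorem \ref{thm:abstract} the coefficient equals $\sum_k\pm\partial_\lambda D_k/D_k$ at $\lambda=0$, and so it is meromorphic. The functions $D_k|_{\lambda=0}$ do not depend on $q,q'$. Thus $\eta\cdot\prod_kD_k|_{\lambda=0}$ is holomorphic for $\re s>\sigma$, and locally bounded uniformly in $q'$. Integrating over $q'$ in a fundamental domain gives the second assertion.
\end{proof}

\subsection{The line $\re s=h$}
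In this subsection and the next we take $\sigma<h$, and we use \eqref{pgt} for $M$ and for its finite covers. There are only $O(te^{ht/2})$ non-primitive classes of length at most $t$, so they can be ignored in asymptotic counts.

\begin{lemma}\label{lem:nozero}
For some $\epsilon>0$, the function $1/\zeta(s,\chi)$ is holomorphic for $\re s>h-\epsilon$ and $\chi$ in a neighborhood of the unitary characters.
\end{lemma}
\begin{proof}
By \eqref{factor} it suffices to show that $D_k$ has no zeros there for $k\ne d$. For a contributing word of length $n$, the matrix $\mathbf F=F_n\cdots F_1$ of \eqref{ext} is the linearized Poincar\'e map of a closed geodesic.

By Lemma \ref{lem:contr}(1), the Hermitian form $|\dot y|^2-|\dot x|^2$ increases strictly at each step. A positive value grows at least by the factor $\theta^{-2}$. A negative value grows in modulus at least by the same factor under a backward step. Applying this to an eigenvector shows that every eigenvalue of $\mathbf F$ has modulus at least $\theta^{-n}$ or at most $\theta^n$. As $\mathbf F$ is symplectic, there are $d$ eigenvalues of each kind. Hence
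\[
|\tr{\textstyle\bigwedge^k}\mathbf F|\le C\theta^n|\det(1-\mathbf F)|\qquad(k\neq d).
\]
Suppose that $\re s>h-\epsilon$ and $|\chi(c)|\le e^{\epsilon\ell(c)}$ for all $c$. By \eqref{ext}, the $n$-th term of the series for $\log D_k$ is then at most $C\theta^nN_n(h-2\epsilon,1)$ in absolute value.

For real $s$ the sum $N_n(s,1)$ has nonnegative terms, and it is log-convex in $s$. It is at most $C^n$ at $s=(h+\sigma)/2$, and at most $n\log\zeta(h+\epsilon)$ at $s=h+\epsilon$. So $N_n(h-2\epsilon,1)=O(n\theta^{-n/2})$ if $\epsilon$ is small, and the series converges.
\end{proof}

Put
\[
Z(s,\chi)=-\partial_s\log\zeta(s,\chi)=\sum_{c\in\cP}\sum_{k\ge1}\ell(c)\chi(c)^ke^{-sk\ell(c)} .
\]

\begin{lemma}\label{lem:line}
For unitary $\chi$, the function $\zeta(s,\chi)$ has no zero or pole with $\re s\ge h$, except for a simple pole at $s=h$ when $\chi=1$.
\end{lemma}
\begin{proof}
The order of the pole at $h+i\tau$ is
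\[
m(\tau,\chi)=\lim_{\epsilon\downarrow0}\epsilon Z(h+\epsilon+i\tau,\chi).
\]
It is a nonnegative integer by Lemma \ref{lem:nozero}. Summation by parts in \eqref{pgt} gives $m(0,1)=1$, and $m(\tau,1)=0$ for $\tau\ne0$. The terms with $k\ge2$ do not affect the limit. So $m(\tau,\chi)$ is the limit of the averages of $\chi(c)e^{-i\tau\ell(c)}$ with respect to the probability measures on $\cP$ proportional to $\ell(c)e^{-(h+\epsilon)\ell(c)}$. Hence $m(\tau,\chi)\ne0$ if and only if $\chi(c)e^{-i\tau\ell(c)}\to1$ in probability.

Suppose that this holds. Reversing geodesics preserves the measures and conjugates $\chi(c)$. So $e^{-2i\tau\ell(c)}\to1$ in probability, which forces $\tau=0$.

The unitary characters with $m(0,\chi)\ne0$ form a subgroup, which is closed by Lemma \ref{lem:nozero}. If it is nontrivial, it contains a character of finite order $r>1$. Then, with probability tending to one, a class of $\cP$ is regular and has $r$ lifts of the same length to the corresponding $r$-fold cover. That cover has entropy $h$, so its zeta function would have a pole of order at least $r$ at $h$. This contradicts \eqref{pgt} for the cover.
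\end{proof}

\subsection{Homology classes}
With these two lemmas we can use the Fourier method of \cite{PhSa,KaSu,Lal,Pol}.

\begin{thm}\label{thm:hom}
There is $C>0$ such that $P_t(\alpha)\sim Ce^{ht}/t^{1+b_1/2}$ for every $\alpha\in H_1(M,\Z)$.
\end{thm}
\begin{proof}
For $\vartheta\in H^1(M,\R)$ put $\chi_\vartheta=e^{i\ang{\vartheta,\cdot}}$. For small $\vartheta$, the function $\zeta(\cdot,\chi_\vartheta)$ has a unique pole $s(\vartheta)$ near $h$. It is simple and depends analytically on $\vartheta$. Reversal of geodesics and complex conjugation show that $s(\vartheta)$ is even and real. By Lemma \ref{lem:line}, $s(\vartheta)<h$ for $\vartheta\ne0$.

Let $\varphi$ be a Schwartz function with compactly supported Fourier transform. For unitary $\chi$ put
\begin{align*}
S_t(\chi)&=\sum_{c,k}\ell(c)\chi(c)^ke^{-hk\ell(c)}\varphi(k\ell(c)-t)\\
&=\lim_{\epsilon\downarrow0}\frac1{2\pi}\int Z(h+\epsilon+i\tau,\chi)\,e^{i\tau t}\hat\varphi(i\tau)\,d\tau .
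\end{align*}
If $\chi$ stays outside a neighborhood of $1$, then $Z(h+i\tau,\chi)$ is smooth in $\tau$, uniformly on the support of the integrand. So $S_t(\chi)=O(t^{-N})$ for every $N$. For small $\vartheta$ the same applies to $Z(s,\chi_\vartheta)-(s-s(\vartheta))^{-1}$. Thus, uniformly in $\vartheta$,
\begin{equation}\label{local}
S_t(\chi_\vartheta)=\int_0^\infty e^{-(h-s(\vartheta))u}\varphi(u-t)\,du+O(t^{-N}).
\end{equation}

We claim that the Hessian of $h-s$ at $0$ is positive definite. For $\vartheta\ne0$ we have $h-s(r\vartheta)=Ar^k+O(r^{k+1})$, with $A>0$ and $k$ even. Take $\varphi\ge0$ with $\int\varphi=1$. The functions $r\mapsto S_t(\chi_{rt^{-1/k}\vartheta})$ are positive definite, and by \eqref{local} they converge pointwise to $e^{-Ar^k}$. So this limit is the characteristic function of a probability measure. For $k>2$ that measure would have zero second moment without being concentrated at $0$. Hence $k=2$, as claimed.

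Now integrate $\overline{\chi(\alpha)}S_t(\chi)$ over all unitary characters and apply Laplace's method. For the positive measures
\[
\mu_t=t^{b_1/2}\sum_{k[c]=\alpha}\ell(c)e^{-hk\ell(c)}\delta_{k\ell(c)-t}
\]
this gives $\int\varphi\,d\mu_t\to C_1\int\varphi\,du$, with $C_1>0$ independent of $\alpha$ and $\varphi$.

Take a strictly positive $\varphi$ in our class, and apply this to all the functions $e^{iru}\varphi(u)$. By L\'evy's continuity theorem, $\mu_t$ converges vaguely to $C_1\,du$. The terms with $k\ge2$ are negligible. So the number of primitive classes in $\alpha$ with length in $(t-1,t]$ is asymptotic to $C_1t^{-1-b_1/2}\int_{t-1}^te^{hu}du$. Summing over the intervals $(t-j-1,t-j]$ proves the theorem, with $C=C_1/h$.
\end{proof}

\subsection{Proof of the main result}
\begin{thm}[Explicit formula]\label{thm:main}
Let $M$ be a closed $C^\infty$ rank one manifold of nonpositive curvature and of dimension $d+1$, and let $\sigma>h_0$. The number of resonances with $\re\rho\ge\sigma$ and $|\im\rho-\tau|\le1$, counted with multiplicity $|m(\rho)|$, is $O((1+|\tau|)^{8d})$. For every $\varphi\in C_c^\infty(\R)$,
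\[
\sum_{c\in\cP}\sum_{k\ge1}\ell(c)\,\varphi(k\ell(c)-t)
=\sum_{\re\rho>\sigma}m(\rho)\,\hat\varphi(\rho)\,e^{\rho t}+O(e^{\sigma t})
\]
as $t\to\infty$, and the series on the right converges absolutely. Moreover $m(h)=1$, and all other resonances have real part less than $h$.
\end{thm}
\begin{proof}
The last assertion is Lemma \ref{lem:line}. Choose $h_0<\sigma'<\sigma''<\sigma$, and write $\zeta=D_-/D_+$ on $\re s>\sigma'$ as in Theorem \ref{thm:cont}. Fix $\sigma_1>\max(h,\sigma)$ such that $|D_\pm|\ge1/2$ for $\re s\ge\sigma_1$.

Consider the disc of radius $\sigma_1-\sigma'$ about $\sigma_1+i\tau$. On it, $|D_\pm|$ is at most $\exp(C\ang\tau^{8d})$ times its value at the center. Fix two smaller concentric discs, of different radii greater than $\sigma_1-\sigma''$. By Jensen's formula, $D_\pm$ has $O(\ang\tau^{8d})$ zeros $\rho$ in the larger one. By the Borel--Carath\'eodory inequality (Landau's lemma; see \cite[\S3.9]{Tit}), on the smaller one
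\[
\frac{D_\pm'}{D_\pm}(s)=\sum_\rho\frac1{s-\rho}+O(\ang\tau^{8d}).
\]
Boundedly many of the smaller discs cover the rectangle $\sigma''\le\re s\le\sigma_1$, $|\im s-\tau|\le1$. This proves the bound on the number of resonances. Since $|s-\rho|^{-1}$ is locally integrable in the plane, it also shows that the area integral of $|\zeta'/\zeta|$ over the rectangle is $O(\ang\tau^{8d})$.

By Fubini's theorem there is a line $\re s=\sigma_2$, with $\sigma''<\sigma_2<\sigma$, which contains no resonance and on which $\ang s^{-8d-2}\zeta'/\zeta$ is integrable. For the same reason there are horizontal segments joining it to the line $\re s=\sigma_1$, at heights $\tau$ tending to $\pm\infty$, over which $|\zeta'/\zeta|$ has integral $O(\ang\tau^{8d})$.

By Fourier inversion, the left side of the formula equals
\[
\frac1{2\pi i}\int_{\re s=\sigma_1}-\frac{\zeta'}{\zeta}(s)\,\hat\varphi(s)\,e^{st}\,ds .
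\]
The function $\hat\varphi$ decays faster than any power of $\ang s$ in vertical strips. So we can move the contour to $\re s=\sigma_2$, where the integral is $O(e^{\sigma_2t})$. The residue at $\rho$ is $m(\rho)\hat\varphi(\rho)e^{\rho t}$. By the bound on the number of resonances, the residues form an absolutely convergent series, and those with $\sigma_2<\re\rho\le\sigma$ contribute $O(e^{\sigma t})$. This proves the theorem.
\end{proof}

\end{document}
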